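# Lagrangian cobordism and K-theory for the four-torus and bielliptic surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every connected weakly exact Lagrangian in a symplectic four-torus or a bielliptic surface is Lagrangian concordant to a linear one. We deduce Muñiz-Brea's conjecture that tropical Lagrangians generate the cobordism group of his bielliptic surface, so that the Biran–Cornea map to the Grothendieck group of its Fukaya category is an isomorphism. We also compute the whole cobordism group of $T^4$. Without local systems, in characteristic 2, the Biran–Cornea map of $T^4$ is an isomorphism. With Novikov-unitary local systems it has a kernel of uncountable rank.

## 1. Introduction

### 1.1. The question

Lagrangians in a symplectic manifold $X$ are closed and embedded. A *cobordism* is a properly embedded Lagrangian $W\subset X\times\mathbb C$ which, outside a compact set, is a union of products of Lagrangians $L_i^\pm$ with horizontal rays. It is a *concordance* if it has one end on each side and is diffeomorphic to $L\times\mathbb R$. A Lagrangian is *weakly exact* if $\omega$ vanishes on $\pi_2(X,L)$.

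Our main examples are
$$T^4=T_1\times T_2,\quad T_i=\mathbb R^2/\mathbb Z^2,\qquad \mathcal K=T^4/\sigma,\quad \sigma(z,w)=\big(z+(\tfrac12,0),-w\big),$$
with their standard symplectic forms.

We use the cobordism group of [MB1, §4.4]. Fix an abelian group $G$ and a homomorphism $\iota:\mathbb Z/2\to G$. A *brane* is a weakly exact Lagrangian with a grading (for the constant quadratic volume form), a Pin structure and a $G$-local system. The group $\operatorname{Cob}(X)$ is generated by branes, with two kinds of relations:

* $\sum L_i^+=\sum L_i^-$ for each cobordism with these decorations that bounds no nonconstant holomorphic disc for some compatible almost complex structure. For $\mathcal K$, the disc condition is imposed on the preimage in $T^4\times\mathbb C$.
* **(R)** Twisting the Pin structure and the local system by the same class in $H^1(L;\mathbb Z/2)$ does not change a brane.

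Disjoint union is addition, and shifting the grading of an orientable brane changes its sign [SS1, §2.4].

Cobordisms induce cone decompositions in the Fukaya category $\mathcal F(X)$ of branes. This gives a surjection
$$\Theta:\operatorname{Cob}(X)\longrightarrow K_0(D^b\mathcal F(X)),$$
due to Biran and Cornea [BC2]; see [BCS] and [MB1, §4.8] for the present setting. The basic question is whether $\Theta$ is an isomorphism.

### 1.2. Previous results

Haug [H] proved that $\Theta$ is an isomorphism for $T^2$. Perrier [P] and Rathel-Fournier [RF] treated surfaces of higher genus, using immersed cobordisms. Bosshard [B] showed that a noncompact variant fails for flexible Weinstein manifolds.

In dimension four, Muñiz-Brea [MB1, Theorem B] proved that $\Theta$ restricts to an isomorphism on the subgroup $\operatorname{Cob}^{\rm trop}(\mathcal K)$ generated by fibres and sections of the Lagrangian torus fibration of $\mathcal K$. Here $G=U_\Lambda$ is the unitary group of the Novikov field $\Lambda$ over $\mathbb C$. He conjectured that this subgroup is everything. Cobordism groups of torus fibres are studied in [SS1, MB2]. To our knowledge the question was open for both $T^4$ and $\mathcal K$.

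### 1.3. New results

Write $X=V/\Pi$ with $V=\mathbb R^4$. A Lagrangian in $X$ is *linear* if it is the image of an affine plane.

**Theorem A.** *Let $X$ be a four-torus with any constant symplectic form, or a bielliptic surface with a flat Kähler form. Every connected weakly exact Lagrangian in $X$ is concordant to a linear one.*

This applies in particular to every homologically nontrivial Lagrangian torus in $T^4$. The concordance $W$ has $\pi_2(X\times\mathbb C,W)=0$, so it bounds no nonconstant holomorphic discs. Every brane structure on an end extends over it. Hence **linear branes generate $\operatorname{Cob}(T^4)$ and $\operatorname{Cob}(\mathcal K)$.**

**Theorem B.** *For every $G$, $\operatorname{Cob}^{\rm trop}(\mathcal K)=\operatorname{Cob}(\mathcal K)$. Consequently, by* [MB1, Theorem B], *$\Theta$ is an isomorphism for $\mathcal K$ and $G=U_\Lambda$.*

**Theorem C.** *Suppose $G$ is 2-divisible, and put $E=(\mathbb R/\mathbb Z)\times G$. Then*
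$$\operatorname{Cob}(T^4)\cong\mathbb Z^5\oplus E^4\oplus\wedge^2E .$$

The fibres of the standard torus fibration of $T^4$, with their local systems, form a family of branes $L_{x,y}$ indexed by $x,y\in E$. In Theorem C, $x\wedge y$ corresponds to $L_{x,y}-L_{x,0}-L_{0,y}+L_{0,0}$. For $G=U_\Lambda$, the group $E=\Lambda^*/T^{\mathbb Z}$ is the group of points of the Tate curve $\mathcal E$.

**Theorem D.** *Let $X=T^4$.*

(a) *For $G=1$, over the Novikov field of $\overline{\mathbb F}_2$, the map $\Theta$ is an isomorphism.*

(b) *For $G=U_\Lambda$, the kernel of $\Theta$ is the kernel of*
$$s:\wedge^2E\to \mathrm{CH}_0(\mathcal E^2),\qquad x\wedge y\mapsto([x]-[0])\times([y]-[0]),$$
*and it has uncountable rank. If $\mathcal E$ is written as $v^2=u(u-1)(u-\lambda)$, the kernel contains $x\wedge y$ whenever $u(x)+u(y)=1$.*

Theorem A gives concordance, and we do not claim Hamiltonian isotopy. As in [MB1], only weakly exact Lagrangians are generators.

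### 1.4. Results used

**(G)** There is no closed exact Lagrangian in $T^*T^k\times\mathbb C^j$ for $j\ge1$. A closed exact Lagrangian in the cotangent bundle of a closed manifold meets the zero section [G].

**(N)** If $N$ is the 2-torus [DGI, Theorem B] or the Klein bottle [GWY, Theorem 1.1], every closed connected exact Lagrangian in $T^*N$ is Hamiltonian isotopic to the zero section. With (G), it follows that any two closed exact Lagrangians in $T^*T^2$ intersect.

**(S)** Let $F$ be a 2-torus and let $J$ be tamed by a product form on $\mathbb P^1\times F$. The $J$-holomorphic spheres in the class $[\mathbb P^1\times\mathrm{pt}]$ are the fibres of a smooth fibration, which depends smoothly on $J$ [Mc].

The recent preprint [GWY] is needed only for Klein bottles, so Theorems C and D do not depend on it. Mirror symmetry enters only in §8 and through [MB1, Theorem B].

Lifting weakly exact Lagrangians to $T^*T^2$ is also the method of [DR], which points out the difficulty of descending the isotopy given by (N). Our starting point is that *concordances* do descend.

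## 2. Concordances descend along abelian covers

**Lemma 2.1.** *Let $\theta$ be a closed 1-form on a connected symplectic manifold $M$, with complete dual vector field. Let $\hat M\to M$ be the cover associated with the kernel of $[\theta]:\pi_1M\to\mathbb R$. If two Lagrangians are concordant in $\hat M$ and each projects injectively to $M$, then their images are concordant in $M$.*

*Proof.* Write $\theta=dh$ on $\hat M$. Then $h(gx)=h(x)+\rho(g)$ for deck transformations $g$, and $\rho(g)\ne0$ for $g\neq1$. Let $\varphi^s$ be the flow of the vector field $Z$ with $\omega(Z,\cdot)=dh$. It preserves $h$ and commutes with deck transformations.

Use coordinates $(t,\tau)$ and the form $dt\wedge d\tau$ on $\mathbb C$. For every smooth function $f(t)$, the map
$$\Psi(x,t,\tau)=\big(\varphi^{f(t)}x,\ t,\ \tau-f'(t)h(x)\big)$$
is a symplectomorphism: its two factors contribute $f'\,dt\wedge dh$ and $-f'\,dt\wedge dh$.

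Let $W$ be the concordance, cylindrical for $|t|\ge t_0$. Suppose distinct points of $W$ have the same image under $\Psi$ followed by projection to $M\times\mathbb C$. They must have the form $(x,t,\tau)$ and $(gx,t,\tau')$, with $g\ne1$ and
$$\tau'-\tau=f'(t)\rho(g).$$
This cannot happen for $|t|\ge t_0$, because the ends project injectively. Only finitely many $g$ can occur, because $W$ has compact projection to $\hat M$.

Choose $K$ with $K|\rho(g)|>2\max_W|\tau|$ for all these $g$. Take $f$ compactly supported, with $f'=K$ on $[-t_0,t_0]$. Then the displayed equation has no solutions. So $\Psi(W)$ projects to an embedded concordance with the required ends. ∎

Recall also that the suspension of an exact Lagrangian isotopy is a concordance.

## 3. Proof of Theorem A

Let $\Gamma\subset\Pi$ be the lattice of translations. Let $L\subset X$ be connected and weakly exact. Choose a component $\tilde L$ of its preimage in $V$. Let $\Delta\subset\Pi$ be its stabiliser, and put $\Delta_0=\Delta\cap\Gamma$.

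**Lemma 3.1.** *The group $\Delta_0$ spans a Lagrangian plane $\ell$. There is a unique affine plane $P$ parallel to $\ell$ such that $\tilde L/\Delta_0$ is exact in $V/\Delta_0=T^*(P/\Delta_0)$. The stabiliser of $P$ in $\Pi$ is $\Delta$, and $\tilde L\cong\mathbb R^2$.*

*Proof.* Represent $a,b\in\Delta_0$ by based loops in the closed Lagrangian $\tilde L/\Delta_0$. Their commutator bounds a disc in $V/\Delta_0$. The disc closes up to a torus of class $a\wedge b$, so its area is $\omega(a,b)$. Weak exactness gives $\omega(a,b)=0$.

Thus $V/\Delta_0\cong T^*T^k\times\mathbb C^{2-k}$, where $k$ is the rank of $\Delta_0$. By weak exactness the Liouville class of $\tilde L/\Delta_0$ vanishes on $\pi_1\tilde L$, so it factors through $\Delta_0$. A unique translation in the cotangent directions therefore makes $\tilde L/\Delta_0$ exact. By (G), $k=2$. This gives $P$, and (N) gives $\tilde L\cong\mathbb R^2$.

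Uniqueness shows that $g\tilde L$ has associated plane $gP$ for all $g\in\Pi$. So $\Delta$ preserves $P$. Conversely, suppose $gP=P$. Then $\tilde L$ and $g\tilde L$ descend to closed exact Lagrangians in the cotangent bundle of the torus $P/(\Delta_0\cap g\Delta_0g^{-1})$. These intersect, so $g\tilde L=\tilde L$. ∎

**Tori.** Here $\Pi=\Gamma$ and $\Delta=\Gamma\cap\ell$. By (N), $\tilde L/\Delta$ is concordant to $P/\Delta$ in $V/\Delta$. Both project injectively to $X$. For $\xi\in\ell$ outside countably many lines, the kernel of $\omega(\xi,\cdot)$ on $\Gamma$ is $\Delta$. Lemma 2.1 with $\theta=\omega(\xi,\cdot)$ proves the theorem.

**Bielliptic surfaces.** In all seven families, $V=V_1\oplus V_2$ is an orthogonal sum of complex lines, and $\Pi$ acts by
$$g(z,w)=(z+a_g,\ \epsilon_gw+b_g).$$
The $\epsilon_g$ are roots of unity, not all equal to 1. The $a_g$ form a lattice in $V_1$. The elements with $a_g=0$ form a lattice $\Gamma_2$ of translations of $V_2$.

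We first show that $\ell=\ell_1\oplus\ell_2$ with $\ell_i\subset V_i$. Otherwise $\ell$ is the graph of an isomorphism $V_1\to V_2$, and it is transverse to $g\ell$ when $\epsilon_g\neq1$. The images of $\tilde L$ and $g\tilde L$ in $V/\Gamma$ then have nonzero intersection number. This is impossible, since they are distinct components of the preimage of $L$.

So $P=P_1\times P_2$. Put
$$\Pi'=\{g\in\Pi:a_g\in\ell_1\}\supset\Delta,\qquad X'=V/\Pi',\qquad L'=\tilde L/\Delta\subset X'.$$
The group $\Pi'/\Gamma_2$ is infinite cyclic. Let $\sigma\in\Pi'$ represent a generator, and let $m$ be the order of $\epsilon_\sigma$.

**Proposition 3.2.** *We have $m\le2$, the quotient $P/\Delta$ embeds in $X'$, and $L'$ is concordant to it in $X'$.*

If $m=1$, then $\Pi'$ consists of translations and the argument for tori applies. The case $m\geq2$ is proved in §4.

For $g\notin\Pi'$, the planes $P$ and $gP$ have disjoint projections to $V_1$. Hence $P/\Delta$ embeds in $X$. For $0\ne\xi\in\ell_1$, the form $\omega(\xi,\cdot)$ descends to $X$, and its associated cover is $X'$. Lemma 2.1 now completes the proof of Theorem A. ∎

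## 4. Proof of Proposition 3.2 for $m\ge2$

We squeeze $L'$ into a cotangent neighbourhood of $P/\Delta$. The use of a holomorphic ruling follows [G, DGI], and the deformation of the symplectic form is Thurston's construction on a fibration. An elementary area estimate replaces neck stretching.

We need one fact about curves.

**Lemma 4.1.** *In a flat symplectic 2-torus $F$, a finite family of disjoint essential circles that is invariant under $-1$ can be straightened by an equivariant Hamiltonian isotopy.*

*Proof.* The quotient $F/\pm1$ is a sphere with four marked points. The family descends to at most two arcs joining marked points in pairs, together with circles separating one pair from the other. Such a system is isotopic to a straight one of the same slope.

Choose the straight model so that the complementary annuli have the same areas as before. Equivariant Moser arguments make the final diffeomorphism, and then the isotopy, area preserving. The flux is a class in $H^1(F;\mathbb R)$ invariant under $-1$, hence zero. ∎

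Choose the origin of $V_2$ at the fixed point of $\sigma$. Choose affine coordinates on $V_1$ in which $\omega_1=dp\wedge dq$, $P_1=\{p=0\}$, and $e=\sigma^m$ is the translation $q\mapsto q+1$. Note that $e\in\Delta$ is central in $\Pi'$. Put $F=V_2/\Gamma_2$, with area form $\omega_2$ and area $A$. We have covers
$$Y=T^*S^1\times V_2\ \longrightarrow\ \hat X=T^*S^1\times F\ \longrightarrow\ X'=\hat X/\sigma .$$

Let $\hat L$ be the preimage of $L'$ in $\hat X$. Call the components of its preimage in $Y$ *sheets*. Each sheet is a cylinder with fundamental group $\langle e\rangle$.

Let $\lambda_Y=p\,dq+\lambda_2$, where $\lambda_2$ is a primitive of $\omega_2$ on $V_2$. All the planes $gP$ with $g\in\Pi'$ lie in $\{p=0\}$. By Lemma 3.1, **$\lambda_Y$ is exact on every sheet.**

### Step 1. A ruling

Give the torus or Klein bottle $L'$ a flat metric. Choose a Weinstein neighbourhood $N=\{|\mathbf p|\le2\delta\}\subset X'$, with flat local coordinates $(\mathbf q,\mathbf p)$ and $\omega=d\mathbf p\wedge d\mathbf q$. Choose $p_0$ with $N\subset\{|p|<p_0\}$.

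Compactify $T^*S^1$ to $\mathbb P^1$ using the coordinate $\exp(2\pi(p+iq))$. Extend $\omega_1|_{\{|p|\le p_0\}}$ to an area form on $\mathbb P^1$, of total area $\mathsf a$. Fix $R$ with $\pi\delta^2R>\mathsf a$.

Choose a path of compatible almost complex structures $J_t$ on $X'$, $0\le t\le1$, such that:

* $J_0$ is the standard product structure;
* $J_t=J_0$ for $|p|\ge p_0$;
* on $N$, the coordinates $R\mathbf p+i\mathbf q$ are $J_1$-holomorphic.

On $N$ the metric of $J_1$ is the flat Kähler metric $R\,d\mathbf p^2+R^{-1}d\mathbf q^2$.

Lift $J_t$ to $\hat X$ and extend it to $\mathbb P^1\times F$. By positivity of intersections, each sphere given by (S) meets each of $\{0\}\times F$ and $\{\infty\}\times F$ once, transversely. Labelling spheres by their points on $\{\infty\}\times F$ gives a smooth family of $\sigma$-equivariant fibrations
$$\varpi_t:\hat X\to F,$$
with $\varpi_0$ the projection. We use the same notation for their equivariant lifts to covers of $F$. The fibres are holomorphic cylinders with fundamental group $\langle e\rangle$.

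### Step 2. No fibre of $\varpi_1:Y\to V_2$ meets two sheets

Suppose a fibre $\Sigma$ meets a sheet $S$ at a point $x$. Choose a generic $\delta'\in(\delta,2\delta)$, and let $N_S$ be the lifted neighbourhood $\{|\mathbf p|\le\delta'\}$ of $S$. The component $\Sigma_S$ of $\Sigma\cap N_S$ through $x$ is a compact smooth subsurface of $\Sigma$, of area at most $\mathsf a$.

We claim that $\Sigma_S$ contains an essential loop of $\Sigma$. Otherwise it lifts to the universal cover of $N_S$. That cover contains a Euclidean ball of radius $\delta'\sqrt R$ about the lift of $x$, and the lifted curve has no boundary in the open ball. Lelong's inequality gives area at least $\pi\delta'^2R>\mathsf a$, a contradiction.

On $N_S$ we have $\mathbf p\,d\mathbf q=-d\phi\circ J_1$, where $\phi=R|\mathbf p|^2/2$. So $\mathbf p\,d\mathbf q$ is positive on the oriented boundary of $\Sigma_S$. The closed form $\lambda_Y-\mathbf p\,d\mathbf q$ is exact on $S$, hence on $N_S$. Therefore
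$$\int_\gamma\lambda_Y>0\quad\text{for every oriented boundary circle $\gamma$ of }\Sigma_S .$$

If $\Sigma$ met a second sheet $S'$, then $\Sigma_S$ and $\Sigma_{S'}$ would be disjoint essential subsurfaces of the cylinder $\Sigma$. The annulus between them would have boundary $-\gamma-\gamma'$, for boundary circles $\gamma$ of $\Sigma_S$ and $\gamma'$ of $\Sigma_{S'}$. By Stokes' theorem its area would be negative, a contradiction.

### Step 3. The projection lies in an annulus

The group $\Delta_0\cap\Gamma_2$ has rank one. So $\varpi_1(\tilde L/e)\subset V_2$ contains a periodic path in the direction $\ell_2$. If $m\ge3$, this path crosses its image under $\sigma$, contrary to Step 2. Thus $m=2$. The planes $gP$ with $g\in\Pi'$ are then all parallel, so $P/\Delta$ embeds in $X'$.

Choose linear coordinates $(x,y)$ on $V_2$ with $\Gamma_2=\mathbb Z^2$ and $\ell_2$ the $x$-axis. Put
$$\mathbb A=(\mathbb R/\mathbb Z)\times\mathbb R,\qquad Q=V/\Delta_0=T^*S^1\times\mathbb A,\qquad \bar L=\tilde L/\Delta_0\subset Q.$$
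The infinite dihedral group $D=\Pi'/\Delta_0$ acts on $Q$ and on $\mathbb A$. Its involutions act on $\mathbb A$ by $\sigma_n(x,y)=(-x,n-y)$, $n\in\mathbb Z$. The subgroup $D_0=\Delta/\Delta_0$ has order one or two.

The compact connected set $B=\varpi_1(\bar L)\subset\mathbb A$ contains an essential loop. By Step 2 it is disjoint from $gB$ for $g\notin D_0$. Take a small connected $D_0$-invariant smooth neighbourhood of $B$, and fill in its complementary discs. The result is an annulus. It is still disjoint from its other translates, since an essential set cannot lie in a disc.

We thus obtain $D_0$-invariant compact essential annuli with
$$B\subset U'\subset\operatorname{int}U,\qquad gU\cap U=\emptyset\quad(g\notin D_0).$$

### Step 4. Inflation

Choose a $\sigma$-invariant 2-form $\eta\geq0$ on $F$, of integral $A$, whose lift to $\mathbb A$ vanishes exactly on $\bigcup_g gU'$. For $k\ge0$ put
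$$\omega_{t,k}=\omega+k\,\varpi_t^*\eta .$$
On the plane $H_t$ that is $\omega$-orthogonal to the fibres, write $\varpi_t^*\eta=r_t\,\omega$, with $r_t\ge0$. The forms $\omega_{t,k}$ are symplectic, and $\hat L$ is Lagrangian for every $\omega_{1,k}$.

Let $Z_t\in H_t$ be defined by $d\varpi_t(Z_t)=\partial_t\varpi_t$. Then
$$\partial_t\omega_{t,k}=d\big(kr_t\,\omega(Z_t,\cdot)\big),$$
so a Moser vector field for the path $t\mapsto\omega_{t,k}$ is
$$-\frac{kr_t}{1+kr_t}\,Z_t .$$

The maps $\varpi_t$ extend smoothly to $\mathbb P^1\times F$ and restrict to diffeomorphisms on the two added tori. Hence $Z_t$ and $\partial_t\varpi_t$ are bounded in the flat metric. For the same reason, $r_t$ is bounded away from zero over any compact subset of $\{\eta>0\}$.

The Moser flow is therefore complete. Flowing from $t=1$ to $t=0$ gives equivariant diffeomorphisms $\psi_k$, smooth in $k$, with $\psi_0=\mathrm{id}$ and $\psi_k^*\omega_{0,k}=\omega_{1,k}$. Along a trajectory $z(t)$,
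$$\frac{d}{dt}\varpi_t(z(t))=\frac{\partial_t\varpi_t}{1+kr_t}.$$
This is $O(1/k)$ over a fixed collar of $\partial U$. For large $k$, no trajectory crosses that collar in unit time, and so
$$\psi_k(\bar L)\subset T^*S^1\times\operatorname{int}U.\tag{1}$$

By Moser's theorem on $F$, there is a smooth family of equivariant diffeomorphisms $\mu_k$ with $\mu_0=\mathrm{id}$ and $\mu_k^*\omega_2=(\omega_2+k\eta)/(1+k)$. Put
$$\kappa_k(q,p,w)=\big(q,\ p/(1+k),\ \mu_k(w)\big).$$
Then $(\kappa_k\psi_k)^*\omega=\omega_{1,k}/(1+k)$. So $\kappa_k\psi_k(\hat L)$ descends to a Lagrangian isotopy of $L'$ in $(X',\omega)$. Let $\bar L_k\subset Q$ be its lift starting at $\bar L$.

### Step 5. Making the isotopy exact

There are unique numbers $b(k),c(k)$ such that $\bar L_k$ is exact when $Q$ is regarded as the cotangent bundle of $\{p=b(k),\,y=c(k)\}$. The isotopy is exact if both are constant. Translating in $p$ makes $b(k)=0$.

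If $D_0$ contains some $\sigma_n$, then $c(k)=n/2$ by symmetry.

Suppose $D_0$ is trivial. After moving the origin of $y$ by a half-integer, $U$ lies between $\sigma_0U$ and $\sigma_1U$. Let $A\vartheta$ be the $\eta$-area between $\sigma_0U'$ and $U'$. The set $\{\eta>0\}\subset F$ has two invariant components, so we can choose $\eta$ to give any $\vartheta\in(0,1)$.

A cylinder joining $\sigma_0\bar L_k$ to $\bar L_k$, with boundary loops in the class of the $x$-circle, has area $2Ac(k)$. Pulling back by $\kappa_k\psi_k$ gives
$$2c(k)=\frac{2c(0)+k\vartheta}{1+k}.$$
This number is never an integer $n$, since $\bar L_k$ and $\sigma_n\bar L_k$ would then be disjoint exact Lagrangians in the same $T^*T^2$. Letting $k\to\infty$ shows that $2c(0)\in(0,1)$. We may therefore choose $\vartheta=2c(0)$, which makes $c(k)$ constant.

### Step 6. Conclusion

Fix a large $k$. By (1), $\bar L_k$ lies over the interior of $\mu_k(U)$. Apply Lemma 4.1 to the boundary circles of the images of $\mu_k(gU)$, $g\in D$, in $F$. We have now moved $L'$, by an exact isotopy, into a set
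$$O=\{y_0<y<y_1\}/\Delta\subset V/\Delta=T^*(P/\Delta)$$
which embeds in $X'$.

The moved Lagrangian is exact in $T^*(P/\Delta)$, so it meets the zero section by (G). Hence $O$ is a fibrewise convex neighbourhood of the zero section.

By (N) there is an exact isotopy to the zero section in $T^*(P/\Delta)$. First shrink the Lagrangian by fibrewise scaling, and then follow the correspondingly scaled isotopy. For a small enough scale this exact isotopy stays in $O$. Its suspension proves Proposition 3.2. ∎

## 5. Relations in a two-torus

The material in this section comes from Haug's work [H]. A *line* in a flat symplectic 2-torus $T$ is a simple closed geodesic.

Let $\beta,\beta'$ be oriented lines whose classes $v,v'$ form a basis of $H_1(T)$. The trace of their surgery [BC1, §6.1], followed by a Hamiltonian suspension, is an embedded pair of pants $W$. Its third end is a line $\beta''$ of class $v+v'$. By translating $W$, every line of that class occurs.

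The map $H_1(W)\to H_1(T)$ is an isomorphism. The Maslov class of $W$ vanishes, because the ends generate $H_1(W)$. Any brane structures on $\beta,\beta'$ inducing their orientations extend over $W$, after even shifts.

Finitely many graded cobordisms in $T\times\mathbb C$ bound no nonconstant holomorphic discs for a common generic almost complex structure, since simple discs have expected dimension $-1$; see [H] and [MB1, §4.9]. The same then holds for their products with lines.

Let $E_T=(\mathbb R/\operatorname{area}(T)\mathbb Z)\times G$. An element $x=(a,g)\in E_T$ acts on line branes by a translation sweeping area $a$ and by multiplying the holonomy by $g$. We write $\beta+x$ for the result. Modulo (R) and even shifts, this action is simply transitive on the branes of a given oriented class.

Translating $W$ and twisting it by local systems on $T$ gives
$$[\beta+x]+[\beta'+x']=[\beta''+x+x'].$$
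It follows that $[\beta+x]-[\beta]=[\beta'+x]-[\beta']$ whenever the two classes form a basis. Any two primitive classes are joined by a chain of bases. So
$$\langle x\rangle:=[\beta+x]-[\beta]\in\operatorname{Cob}(T)$$
is independent of $\beta$, and is therefore additive in $x$.

Every primitive class is reached, up to sign, from a given basis by repeatedly passing from a basis $v,v'$ to $v\pm v'$. We call this *Euclidean induction*. It gives:

**(T)** Every line brane is an integer combination of the elements $\langle x\rangle$ and any two fixed line branes whose classes form a basis.

## 6. Proof of Theorem B

Write $\mathcal T=\operatorname{Cob}^{\rm trop}(\mathcal K)$. By (R), it contains every brane supported on a fibre or a section.

Call a line in $T_i$ *invariant* if $\sigma$ preserves it, and *free* otherwise. A free line is disjoint from its image. A line of class $(r,r')$ in $T_1$ is invariant exactly when $r'$ is even.

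Let $\alpha\cdot\beta\subset\mathcal K$ be the image of a product of lines $\alpha\times\beta$. It is a Klein bottle if both lines are invariant, and a copy of $\alpha\times\beta$ otherwise. Two cases are tropical by definition:

* it is a fibre if both lines have class $(0,1)$;
* it is a section if $\alpha$ has class $(1,2j)$ and $\beta$ is invariant of class $(1,j')$.

By §3, it suffices to show that every brane on every $\alpha\cdot\beta$ lies in $\mathcal T$.

**The cobordisms used.** We use images $Z\subset\mathcal K\times\mathbb C$ of products of a line with an embedded graded cobordism $W$ in the other factor. Either the line will be free, or both the line and $W$ will be invariant. In both cases $Z$ is embedded.

By §5, its preimage in $T^4\times\mathbb C$ satisfies the disc condition. Its Maslov class vanishes, since it vanishes on a finite cover. The class $w_1(Z)$ is the restriction of the class of the double cover $T^4\to\mathcal K$, which has an integral lift. So $w_2(Z)=w_1(Z)^2=0$, and $Z$ is Pin.

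When $Z$ is connected, (R) then shows that a brane structure on an end extends over $Z$ provided its local system and the sign twists of that local system extend. When the line is free, product structures give homomorphisms $\operatorname{Cob}(T_i)\to\operatorname{Cob}(\mathcal K)$.

**Step 1.** *If $\alpha$ has class $(1,0)$ or $(1,2)$ and $\beta$ is invariant, all branes on $\alpha\cdot\beta$ lie in $\mathcal T$.*

Use Euclidean induction on the class of $\beta$, starting from the sections with classes $(1,0)$ and $(1,1)$.

An invariant line $\beta''$ of class $v+v'$ contains two fixed points of $-1$, say $o$ and $o+(v+v')/2$. Take the invariant lines of classes $v$ and $v'$ through $o+v/2$. The local model of surgery and its trace are invariant under $-1$. With Lemma 4.1, we obtain an invariant pair of pants $W$ with third end $\beta''$.

The cobordism $Z=(\alpha\times W)/\sigma$ is the mapping torus of $-1$ on $W$. Thus
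$$H_1(Z)=\mathbb Z\oplus H_1(T_2;\mathbb Z/2),$$
and $H_1(\alpha\cdot\beta'')=\mathbb Z\oplus\mathbb Z/2$ is a direct summand. So every brane on this end extends. The other two ends lie in $\mathcal T$ by induction.

**Step 2.** *If $\beta$ is invariant, every brane on $\alpha\cdot\beta$ whose holonomy along $\beta$ has order at most two lies in $\mathcal T$.* This includes all Klein bottle branes.

Use Euclidean induction on the class of the image of $\alpha$ in the torus $T_1/\sigma$. Step 1 supplies a basis.

For a pair of pants $\bar W\subset(T_1/\sigma)\times\mathbb C$ with preimage $W$, the cobordism $Z=(W\times\beta)/\sigma$ is a nonorientable circle bundle over $\bar W$ with a section. Hence $H_1(Z)=H_1(\bar W)\oplus\mathbb Z/2$, the last summand being generated by $\beta$. The given local system extends. Its restrictions to the other ends satisfy the same holonomy condition.

**Step 3.** *If $\beta$ is free of class $(0,1)$, all branes on $\alpha\cdot\beta$ lie in $\mathcal T$.*

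Fix a brane structure on $\beta$. The resulting homomorphism $\operatorname{Cob}(T_1)\to\operatorname{Cob}(\mathcal K)$ sends branes of class $(0,1)$ to fibres. By (T), it suffices to find one brane $\alpha$ of class $(1,0)$ with $\alpha\cdot\beta\in\mathcal T$.

Take an invariant line $\beta'$ of class $(1,0)$. Surger it equivariantly with $\beta\cup\sigma\beta$, and straighten the result by Lemma 4.1. This gives an invariant four-holed sphere $W$ whose remaining end is an invariant line of class $(1,2)$.

The classes of $\beta,\sigma\beta,\beta'$ form a basis of $H_1(W)$. So $W$ is graded, and $Z=(\alpha\times W)/\sigma$ has
$$H_1(Z)=\mathbb Z\oplus\mathbb Z[\beta]\oplus\mathbb Z/2 .$$
Thus $Z$ has a brane structure whose torus end is, modulo (R), the product of the given $\beta$ with some brane on $\alpha$. The other two ends are sections.

**Step 4.** *If $\alpha$ is free, all branes on $\alpha\cdot\beta$ lie in $\mathcal T$.*

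By (T), $\beta$ is a combination of free branes of class $(0,1)$ and one invariant brane of class $(1,0)$ with trivial holonomy. Apply Steps 3 and 2.

**Step 5.** *If $\beta$ is free, all branes on $\alpha\cdot\beta$ lie in $\mathcal T$.*

By (T), $\alpha$ is a combination of branes of classes $(0,1)$ and $(1,1)$. These are free, so Step 4 applies.

Steps 2, 4 and 5 cover all cases. ∎

## 7. Proof of Theorem C

### 7.1. The invariants

Graded Lagrangians in $T^4$ and $T^4\times\mathbb C$ are oriented, so their Pin structures are spin structures.

Choose an $\mathbb R/\mathbb Z$-connection on $T^4$ with curvature $\omega$. It is flat on every Lagrangian. Its holonomy, together with the local system of a brane $L$, defines a class
$$\chi_L\in H^1(L;E).$$
Adding $t\,d\tau$ gives a connection on $T^4\times\mathbb C$ that is flat on every cobordism. Hence the classes $\chi_L$ of the ends extend over any decorated cobordism.

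Let $\theta_1,\dots,\theta_4$ be the coordinate basis of $H^1(T^4;\mathbb Z)$. Let $q_L(\theta_j)\in\Omega_1^{\rm Spin}=\mathbb Z/2$ be the class of a regular fibre of the $j$-th coordinate map $L\to S^1$. Define
$$\begin{aligned}
I_0(L)&=[L]\in\ker\big(\omega:H_2(T^4)\to\mathbb Z\big)\cong\mathbb Z^5,\\
I_1(L)&=\big(\langle\theta_j\cup\chi_L,[L]\rangle+\iota q_L(\theta_j)\big)_{j}\in E^4,\\
I_2(L)&=(\chi_L)_*[L]\in H_2(BE;\mathbb Z)=\wedge^2E ,
\end{aligned}$$
where $E$ is discrete. For a torus with oriented basis $a,b$, we have $I_2(L)=\chi_L(a)\wedge\chi_L(b)$. These invariants extend the flux obstructions of [SS1, §2] and [SS2, §7].

All three are bordism invariants of the decorated surface. They also respect (R). Twisting by $\nu\in H^1(L;\mathbb Z/2)$ changes each of the two terms of $I_1$ by $\iota\langle\theta_j\cup\nu,[L]\rangle$, and these changes cancel. It does not change $I_2$, because a 2-torsion element wedges to zero with every element of a 2-divisible group.

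We show that $I=(I_0,I_1,I_2)$ is an isomorphism.

### 7.2. Differences of parallel branes

Let $e_i,f_i$ be a symplectic basis of $H_1(T_i)$, with $e_i$ the fibre direction. Fix line branes $\mathbf e_i,\mathbf f_i$ in these classes. Taking products gives a bilinear map
$$\boxtimes:\operatorname{Cob}(T_1)\times\operatorname{Cob}(T_2)\to\operatorname{Cob}(T^4).$$
Put $L_{x,y}=(\mathbf e_1+x)\boxtimes(\mathbf e_2+y)$, and
$$b(x,y)=\langle x\rangle\boxtimes\langle y\rangle=L_{x,y}-L_{x,0}-L_{0,y}+L_{0,0}.$$

The group $\mathrm{Sp}_4(\mathbb Z)$ acts on $\operatorname{Cob}(T^4)$, and it acts transitively on rational Lagrangian planes. It is generated by $\mathrm{SL}_2(\mathbb Z)^2$ and the map $\gamma$ that fixes $e_1,e_2$ and sends
$$f_1\mapsto f_1+e_2,\qquad f_2\mapsto f_2+e_1 .$$

**Lemma 7.1.** *The bilinear map $b$ is alternating.*

*Proof.* For any $x_0,y_0$, the function $x\mapsto L_{x_0+x,y_0}$ is a constant plus a homomorphism. Choose an element of $\mathrm{Sp}_4(\mathbb Z)$ sending $e_1\mapsto e_1$ and $e_2\mapsto e_2-e_1$. For suitable $x_0,y_0$, it carries this function to $x\mapsto L_{x,x}$.

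Thus $x\mapsto b(x,x)$ is additive. So $4b(x,x)=b(2x,2x)=2b(x,x)$, which gives $b(2x,2x)=0$. Now use 2-divisibility. ∎

Define $\Phi:E^4\oplus\wedge^2E\to\operatorname{Cob}(T^4)$ by $\Phi(x\wedge y)=b(x,y)$ and
$$\Phi(x_1,\dots,x_4)=\langle x_1\rangle\boxtimes\mathbf e_2+\langle x_2\rangle\boxtimes\mathbf f_2+\mathbf e_1\boxtimes\langle x_3\rangle+\mathbf f_1\boxtimes\langle x_4\rangle .$$
Let $C$ be its image.

On $E^4$, the map $I_1\Phi$ is a signed permutation. On $\wedge^2E$, we have $I_1\Phi=0$ and $I_2\Phi=\mathrm{id}$. Hence $I_0$ vanishes on $C$, and
$$(I_1,I_2):C\xrightarrow{\ \cong\ }E^4\oplus\wedge^2E.\tag{2}$$

**Lemma 7.2.** *The subgroup $C$ is $\mathrm{Sp}_4(\mathbb Z)$-invariant. It contains the difference of any two linear branes with the same oriented direction.*

*Proof.* By (T) and bilinearity, $C$ is the subgroup generated by differences of parallel, equally oriented product branes. It is therefore invariant under $\mathrm{SL}_2(\mathbb Z)^2$.

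The formula for $\Phi$ shows that differences in the three directions $e_1\wedge e_2$, $e_1\wedge f_2$ and $f_1\wedge e_2$ already generate $C$. The map $\gamma$ preserves each of these planes, so it preserves $C$. Transitivity gives the second assertion. ∎

### 7.3. The quotient

By Theorem A and Lemma 7.2, $\operatorname{Cob}(T^4)/C$ is generated by symbols $[a\wedge v]$, one for each oriented rational Lagrangian plane. Reversing the orientation changes the sign. Products of lines with pairs of pants, transported by $\mathrm{Sp}_4(\mathbb Z)$, give
$$[a\wedge(v+v')]=[a\wedge v]+[a\wedge v']\tag{3}$$
whenever $\omega(v,v')=\pm1$ and $a$ is primitive and $\omega$-orthogonal to $v,v'$.

Let $M$ be the subgroup generated by product planes and by graphs of antisymplectic isomorphisms $\varphi:H_1(T_1)\to H_1(T_2)$. By (3), the product planes are generated by the four coordinate ones.

For a basis $a,a'$ of $H_1(T_1)$, relation (3) gives
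$$[(a+\varphi a)\wedge(a'+\varphi a'+\varphi a)]=[(a+\varphi a)\wedge(a'+\varphi a')]+[a\wedge\varphi a].$$
So composing $\varphi$ with a transvection changes its graph by a product plane. Transvections generate $\mathrm{SL}_2(\mathbb Z)$. Hence $M$ is generated by the five planes
$$e_1\wedge e_2,\quad e_1\wedge f_2,\quad f_1\wedge e_2,\quad f_1\wedge f_2,\quad (e_1+e_2)\wedge(f_1-f_2).$$

The group $\mathrm{SL}_2(\mathbb Z)^2$ preserves $M$. The maps $\gamma^{\pm1}$ fix the first three planes. They send the last two to the graphs
$$(f_1\pm e_2)\wedge(f_2\pm e_1),\qquad (e_1+e_2)\wedge\big((f_1\mp e_1)-(f_2\mp e_2)\big).$$
So $M$ is $\mathrm{Sp}_4(\mathbb Z)$-invariant, and by transitivity $M=\operatorname{Cob}(T^4)/C$.

The homology classes of the five generators form a basis of $\mathbb Z^5$. Thus $I_0$ is an isomorphism on this quotient. Together with (2), this proves Theorem C. ∎

## 8. Proof of Theorem D

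We use Abouzaid's mirror theorem [A, Corollary 1.2], in the form with rank-one local systems used in [MB1, §4.2].

**(M)** There is a fully faithful exact functor $D^b\mathcal F(T^4)\to D^b\mathrm{Coh}(\mathcal E^2)$ whose image split-generates. Suitably normalised, it sends $L_{x,y}$ to the skyscraper sheaf at $(x,y)$.

In case (a), $E=\mathbb R/\mathbb Z$ is embedded in the Tate curve by $r\mapsto T^r$.

The induced map on $K_0$ is injective, by Thomason's theorem on dense subcategories [Th]. Also, $\mathrm{CH}_0$ injects into $K_0$ for a smooth projective surface [F, Example 15.3.6]. So a combination of the $L_{x,y}$ lies in $\ker\Theta$ exactly when the corresponding zero-cycle is rationally trivial.

### 8.1. The kernel lies in $\wedge^2E$

Let $z\in\ker\Theta$. The Euler pairing on $K_0$ is, up to sign, the intersection pairing, which is nondegenerate on $\mathbb Z^5$. Hence $I_0(z)=0$ and $z\in C$.

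On $C$, regard $I_1$ as taking values in $H_1(T^4)\otimes E$. It sends a difference of parallel branes with the same spin structure to the Poincaré dual of the change in $\chi_L$. So it is $\mathrm{Sp}_4(\mathbb Z)$-equivariant. The subgroup $\ker\Theta$ is invariant as well.

Suppose $I_1(z)\ne0$. After applying an element of $\mathrm{Sp}_4(\mathbb Z)$, we may assume $y=\omega(e_1,I_1(z))\in E$ is nonzero. Let $\mathsf t$ be the transvection along $e_1$. Then $z'=\mathsf tz-z$ lies in $\ker\Theta$ and has $I_1(z')=\pm e_1\otimes y$. By (2),
$$z'\in\pm\,\mathbf e_1\boxtimes\langle y\rangle+\Phi(\wedge^2E).$$
The corresponding zero-cycle has Albanese image $(0,\pm y)\ne0$, a contradiction.

Thus $\ker\Theta=\Phi(\ker s)$, in both cases (a) and (b).

### 8.2. Proof of (a)

Extend scalars to the completed algebraic closure of the Novikov field. It suffices to show that
$$(x,y)\mapsto\operatorname{val}x\wedge\operatorname{val}y\in\wedge^2(\mathbb R/\mathbb Z)$$
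respects rational equivalence, since it is then a left inverse of $s$.

Let $(x,y):\mathcal C\to\mathcal E^2$ be a map from a smooth projective curve, and let $h\ne0$ be a rational function on $\mathcal C$. Choose a Berkovich skeleton of $\mathcal C$ with one infinite ray for each zero or pole $c$ of $h$. Put $X=\operatorname{val}x$, $Y=\operatorname{val}y$ and $H=\operatorname{val}h$.

Locally $x$ and $y$ lift to invertible analytic functions. The non-archimedean Poincaré–Lelong formula ([Thu]; see also [BPR, Theorem 5.15]) gives the following facts.

* The functions $X,Y,H$ are affine on edges, with integer slopes $X',Y',H'$.
* The outgoing slopes of each function sum to zero at every vertex.
* On the ray to $c$, the functions $X,Y$ are constant and $H'=\operatorname{ord}_ch$.

Along an oriented edge, the element
$$H'\,(X\wedge Y)+X'\,(Y\wedge H)+Y'\,(H\wedge X)\in\wedge^2(\mathbb R/\mathbb Z)$$
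is constant: on expanding, the terms containing the displacement cancel in pairs. It changes sign with the orientation, and its sum over the outgoing edges at a vertex is zero.

Sum over all vertices. The bounded edges cancel, leaving
$$\sum_c\operatorname{ord}_c(h)\,X(c)\wedge Y(c)=0,$$
as required. ∎

### 8.3. Proof of (b)

The field $\Lambda$ is algebraically closed, so $\mathcal E$ has a Legendre form. We have $\lambda\ne\frac12$, because $j(\mathcal E)=T^{-1}+\cdots\ne1728$.

Let $\mathcal C$ be the normalisation of the closure of $\{u(x)+u(y)=1\}$ in $\mathcal E^2$. Its function field is
$$\Lambda\Big(u,\ \sqrt{u(u-1)(u-\lambda)},\ \sqrt{u(u-1)(u-1+\lambda)}\Big).$$
So $\mathcal C$ is a connected biquadratic cover of $\mathbb P^1$ with five branch points, and has genus two.

Its quotient by $(x,y)\mapsto(-x,-y)$ is the conic $w^2=(u-\lambda)(u-1+\lambda)$. Hence the class of $[(x,y)]+[(-x,-y)]$ in $\mathrm{CH}_0(\mathcal E^2)$ is constant along $\mathcal C$. Since $[x]+[-x]=2[0]$ on $\mathcal E$, the class
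$$2s(x\wedge y)=s(x\wedge y)+s\big((-x)\wedge(-y)\big)$$
is also constant. It vanishes at the origin, where $u=\infty$.

The class $s(x\wedge y)$ lies in the Albanese kernel, which is torsion-free by Roitman's theorem [R]. So $s(x\wedge y)=0$ on all of $\mathcal C$.

A curve of geometric genus two lies in no proper algebraic subgroup of $\mathcal E^2$. Hence $x$ and $y$ are $\mathbb Z$-independent at all but countably many points of $\mathcal C$. At these points $x\wedge y$ is nonzero in $\wedge^2E=\wedge^2_{\mathbb Q}(E\otimes\mathbb Q)$.

If $\ker s$ had countable rank, it would lie in $\wedge^2E'$ for a countable subspace $E'\subset E\otimes\mathbb Q$. A nonzero $x\wedge y\in\wedge^2E'$ has $x,y\in E'$. Since $E$ has countable torsion, only countably many pairs $(x,y)$ could occur. But $\mathcal C(\Lambda)$ is uncountable. ∎

**Remark.** The invariants of §7.1 use neither embeddedness nor the absence of discs. By Theorem C, sums of branes in $T^4$ related by an immersed, possibly obstructed, decorated cobordism are therefore already equal in $\operatorname{Cob}(T^4)$. The invariants also persist for the cylindrical cobordisms of [SS1], since the form on the cylinder is exact. Neither enlargement of the class of cobordisms removes the kernel in Theorem D(b).
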